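\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{ThmIntro}{Theorem}
\newtheorem{CorIntro}[ThmIntro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Transferring isometric actions to $L_q$-spaces]{Transferring isometric actions to $L_q$-spaces:\\ which spaces and which exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marrakchi and de la Salle showed that an affine isometric action on $L_p$ can be transferred to $L_q$ for $q\geq p$, displacements being raised to the power $p/q$. We extend their theorem from $L_p$ to all Musielak--Orlicz spaces of upper type $q$, and we prove a converse: among separable symmetric spaces whose fundamental function is $o(\sqrt t)$ at infinity, only the Orlicz spaces of upper type $q$ allow such a transfer. We also show that for $p>2$ no power other than $p/q$ is possible, even without equivariance. In particular, no snowflake of $L_p$ has a bi-Lipschitz embedding into $L_p$ when $p>2$, which solves a problem stated by Naor. As an application, we determine the displacement functions of the actions of $\Isom(L_p)$ on $L_q$ and answer two questions of Marrakchi and de la Salle.
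\end{abstract}
\maketitle

\section{Introduction}

An affine isometric action $\alpha$ of a group on a Banach space has a displacement function $g\mapsto\|\alpha_g(0)\|$. Property (T) and the Haagerup property are statements about the displacement functions that come from Hilbert spaces, and their analogues for $L_p$-spaces have been much studied since \cite{BFGM}. The basic comparison between different exponents is due to Marrakchi and de la Salle \cite[Theorem 1]{MdlS}: if $0<p\leq q<\infty$, then to each continuous affine isometric action $\alpha$ of a topological group $G$ on an $L_p$-space there corresponds such an action $\beta$ on an $L_q$-space with
\begin{equation}\label{eq:MdlS}
\|\beta_g(0)\|_q^q=\|\alpha_g(0)\|_p^p\qquad(g\in G).
\end{equation}
The non-equivariant form of this result goes back to Mendel and Naor \cite[Remark 5.10]{MN04}. In this paper we ask which spaces can take the place of $L_p$ in \eqref{eq:MdlS}, and which other relations between the two displacements can be achieved.

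Our first theorem replaces $\|f\|_p^p$ by a general modular $I_\Phi(f)=\int\Phi(x,|f(x)|)\rd\mu(x)$. We say that $\Phi$ has \emph{upper type $q$} with constant $D$ if $\Phi(x,\lambda t)\leq D\lambda^q\Phi(x,t)$ for all $\lambda\geq1$. The remaining definitions are in Section \ref{sec:prelim}.

\begin{ThmIntro}\label{thm:transfer}
Let $0<q<\infty$ and let $L_\Phi$ be a Musielak--Orlicz space, where $\Phi$ has upper type $q$ with constant $D$. Let $\alpha$ be a continuous action of a topological group $G$ on $L_\Phi$ by modular isometries. Then $G$ has a continuous affine isometric action $\beta$ on an $L_q$-space such that
\[ C^{-1}I_\Phi(\alpha_g(0))\leq\|\beta_g(0)\|_q^q\leq C\,I_\Phi(\alpha_g(0))\qquad(g\in G),\]
where $C$ depends only on $q$ and $D$. If $\Phi(x,t)=t^{p(x)}$ with $0<p(x)\leq q$, one can take $C=1$.
\end{ThmIntro}

The case of a constant exponent $p(x)$ is \eqref{eq:MdlS}. Non-equivariant embeddings between Orlicz sequence spaces were constructed by Kraus \cite{Kraus}.

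Let $p_G$ be the critical constant of \cite{MdlS}, that is, the infimum of those $p$ for which $G$ has a continuous affine isometric action on an $L_p$-space with unbounded orbits. Because $C$ is uniform in $\Phi$, Theorem \ref{thm:transfer} shows that $p_G$ governs all symmetric (rearrangement invariant) spaces.

\begin{CorIntro}\label{cor:boyd}
Let $G$ be a compactly generated locally compact group and $E$ a symmetric space with upper Boyd index $q_E<p_G$. Then every continuous affine isometric action of $G$ on a space $E(X,\mu)$ with measure preserving linear part has bounded orbits.
\end{CorIntro}

For a second countable group with property (T) one has $p_G>2$ \cite{BFGM}, so this covers every $E$ with $q_E\leq2$. Fixed point properties on Orlicz spaces were studied earlier by Tanaka \cite{Tanaka}.

The proof of Theorem \ref{thm:transfer} is a development of the construction in \cite{MdlS}. Its converse needs a different method, and is our main result. Write $\phi_E(t)=\|1_{(0,t)}\|_E$.

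\begin{ThmIntro}\label{thm:spaces}
Let $1\leq q<\infty$ and let $E$ be a separable symmetric space on $(0,\infty)$ with $\liminf_{t\to\infty}\phi_E(t)/\sqrt t=0$. The following are equivalent.
\begin{enumerate}[\rm (i)]
\item For every continuous affine isometric action $\alpha$ of a topological group $G$ on $E$ with measure preserving linear part, there is a continuous affine isometric action $\beta$ on an $L_q$-space such that $\alpha_g(0)$ and $\beta_g(0)$ are bounded on the same subsets of $G$.
\item $E$ embeds coarsely into an $L_q$-space.
\item $E$ embeds uniformly into an $L_q$-space.
\item Up to an equivalent norm, $E$ is an Orlicz space $L_\Phi$ with $\Phi$ of upper type $q$.
\end{enumerate}
\end{ThmIntro}

For instance, the Lorentz space $L_{p,s}$ with $2<p<\infty$, $1\leq s<\infty$ and $s\neq p$ is not an Orlicz space, so it embeds coarsely in no $L_q$. Some hypothesis on $\phi_E$ is needed, since $L_2$ embeds in $L_1$. For $E=L_p$ ours means $p>2$. In that range the exponent in \eqref{eq:MdlS} is also forced. The symbol $\asymp$ denotes equality up to multiplicative constants.

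\begin{ThmIntro}\label{thm:exponent}
Let $2<p<\infty$ and $0<q<\infty$. Let $\omega:[0,\infty)\to[0,\infty)$ be nondecreasing and not identically zero, with $\lim_{t\to0}\omega(t)=0$. The following are equivalent.
\begin{enumerate}[\rm (i)]
\item For every continuous affine isometric action $\alpha$ of a topological group on an $L_p$-space, there is such an action $\beta$ on an $L_q$-space with $\|\beta_g(0)\|_q\asymp\omega(\|\alpha_g(0)\|_p)$.
\item There is a map $f$ from $\ell_p$ to an $L_q$-space with $\|f(x)-f(y)\|_q\asymp\omega(\|x-y\|_p)$.
\item $p\leq q$ and $\omega(t)\asymp t^{p/q}$.
\end{enumerate}
\end{ThmIntro}

\begin{CorIntro}\label{cor:snow}
Let $2<p\leq q<\infty$ and $0<\theta\leq1$. The snowflake $(L_p,\|x-y\|_p^\theta)$ has a bi-Lipschitz embedding into $L_q$ if and only if $\theta=p/q$. In particular, it has none into $L_p$ when $\theta<1$.
\end{CorIntro}

Here $L_p=L_p([0,1])$. Two restrictions were already known. The necessity of $p\leq q$ follows from the metric cotype of Mendel and Naor \cite{MN08}. The bound $\theta\leq p/q$, conjectured in \cite{NS}, was proved by Naor \cite{Naor16} using discrete Riesz transforms. Our argument gives both again. What is new in Corollary \ref{cor:snow} is the bound $\theta\geq p/q$. Naor \cite{Naor21} states as open the problem of whether some snowflake of some $L_p$, $p>2$, embeds into $L_p$. He also asks whether any infinite dimensional Banach space has a snowflake that does not embed into it. Corollary \ref{cor:snow} settles both problems. (Related work on embeddings into $L_p$ has been announced by Eskenazis and Naor; we have not seen it.) The situation for $p\leq2$ is different: there every small exponent is possible, by passing through a Hilbert space.

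For the group $\Isom(L_p)$ of all affine isometries, with the topology of pointwise convergence, the rigidity is exact.

\begin{ThmIntro}\label{thm:isom}
Let $2<p<\infty$ and $1<q<\infty$. For every continuous affine isometric action $\beta$ of $\Isom(L_p)$ on an $L_q$-space, there are a point $v$ and a constant $C\geq0$ such that
\[\|\beta_g(v)-v\|_q^q=C\|g(0)\|_p^p\qquad(g\in\Isom(L_p)).\]
We have $C=0$ if $q<p$, and also if $q=p$ and the linear part of $\beta$ is measure preserving.
\end{ThmIntro}

Thus the critical constant of $\Isom(L_p)$ is $p$. For $q>p$, the action in \eqref{eq:MdlS} can be chosen with measure preserving linear part, and \cite[Question 4.5]{MdlS} asks whether this remains true for $q=p$. By Theorem \ref{thm:isom} it does not. On the other hand, \cite[Question 4.6]{MdlS} has a positive answer.

\begin{CorIntro}\label{cor:isom}
For $0<p,q<\infty$, the topological group $\Isom(L_q)$ contains a closed copy of $\Isom(L_p)$ exactly when $p\leq\max(2,q)$.
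\end{CorIntro}

All the converse statements come from Theorem \ref{thm:additive}, which says that a permutation invariant displacement function on a space such as $\ell_p$, $p>2$, is a sum of functions of one coordinate. The reason is the following. For a cocycle $b$ on an abelian group, the difference $b(x+y)-b(y)$ stays on a sphere as $y$ varies. The Mazur map sends this sphere to a Hilbert space, where symmetry forces the difference to be constant on the vectors $y$ disjoint from $x$.

Section \ref{sec:prelim} collects definitions and standard facts. Theorem \ref{thm:transfer} and Corollary \ref{cor:boyd} are proved in Section \ref{sec:transfer}, and the additivity theorem in Section \ref{sec:additive}. We deduce Theorems \ref{thm:spaces} and \ref{thm:exponent} in Section \ref{sec:converse}, and treat $\Isom(L_p)$ in Section \ref{sec:isom}.

\section{Preliminaries}\label{sec:prelim}

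Unless otherwise stated, scalars are complex and measure spaces are standard and $\sigma$-finite. Our non-embedding proofs use only real vectors in the source, so they apply to real spaces too.

\subsection*{Linear isometries}
By the Banach--Lamperti theorem \cite{Lamperti}, a surjective linear isometry of $L_r(X,\mu)$, $r\neq2$, has the form $f\mapsto w\cdot(f\circ\theta^{-1})$ with $\theta$ a nonsingular automorphism. An operator of this form, on any function space, is called \emph{measure preserving} if $\theta$ preserves $\mu$ and $|w|=1$.

Let $2<r<\infty$. The Mazur map $M(f)=f|f|^{r/2-1}$ is a uniform homeomorphism between the unit spheres of $L_r$ and $L_2$ \cite[Theorem 9.1]{BL}. By the formula above, it conjugates surjective linear isometries of $L_r$ to unitary operators.

We also use the Alaoglu--Birkhoff theorem \cite{AB}. If $H$ is a group of linear isometries of $L_r$, then the closed convex hull of each orbit $Hv$ contains exactly one $H$-invariant vector $P_Hv$, and $P_H$ is a linear contractive projection. By uniqueness, $P_H$ is constant on this hull and commutes with every linear isometry that normalizes $H$.

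\subsection*{Displacement functions}
As in \cite{MdlS}, $K^q(G)$ is the set of functions $g\mapsto\|\beta_g(0)\|_q^q$, where $\beta$ runs over the continuous affine isometric actions of $G$ on $L_q$-spaces. We write $\beta_g=\pi(g)+b(g)$, so that $b(gh)=b(g)+\pi(g)b(h)$. Direct sums show that $K^q(G)$ is a convex cone, and \eqref{eq:MdlS} says that it increases with $q$. The Gaussian construction \cite[Proposition 3.1]{MdlS} gives, for all $q>0$,
\begin{equation}\label{eq:gauss}
\psi\in K^2(G)\implies\psi^{q/2}\in K^q(G),
\end{equation}
through an action with measure preserving linear part.

\begin{lemma}\label{lem:lattice}
Let $\pi$ be a representation, not assumed continuous, of a topological group $G$ by lattice isometries of the real $L_q$-space of an arbitrary measure. If $b$ is a continuous cocycle for $\pi$ with separable range, then $\|b\|_q^q\in K^q(G)$.
\end{lemma}
\begin{proof}
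Let $W$ be the closed vector sublattice generated by $b(G)$. The identity $\pi(g)b(h)=b(gh)-b(g)$ shows that $W$ is invariant and that each $b(h)$ has a continuous orbit map. The vectors with a continuous orbit map form a closed sublattice, so $\pi$ is continuous on $W$. As a separable closed sublattice of an $L_q$-space, $W$ is lattice isometric to the real $L_q$-space of a standard measure. It remains to complexify.
\end{proof}

\subsection*{Musielak--Orlicz spaces}
Let $\Phi:X\times[0,\infty)\to[0,\infty)$ be measurable and of upper type $q$. We always assume that each $\Phi(x,\cdot)$ is continuous, nondecreasing, and vanishes exactly at $0$. The Musielak--Orlicz space is $L_\Phi=\{f:I_\Phi(f)<\infty\}$, where $f_i\to f$ means $I_\Phi(f_i-f)\to0$. A \emph{modular isometry} is a bijection $g$ of $L_\Phi$ that satisfies $I_\Phi(gf-gf')=I_\Phi(f-f')$ and has the form
\begin{equation}\label{eq:modular}
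(gf)(\theta x)=w(x)f(x)+c(x),
\end{equation}
with $\theta$ a nonsingular automorphism and $w$ nowhere zero. The triple $(\theta,w,c)$ is determined by $g$ almost everywhere. An action is continuous if its orbit maps are.

For $\Phi=t^p$ with $p\neq2$, every surjective affine isometry is modular. For $p=2$, \eqref{eq:gauss} replaces any action by a modular one with the same displacement. So Theorem \ref{thm:transfer} does contain \eqref{eq:MdlS}.

If $\Phi$ is convex and independent of $x$, then $L_\Phi$ is an \emph{Orlicz space}, with norm $\|f\|=\inf\{\lambda>0:I_\Phi(f/\lambda)\leq1\}$. In this case
\begin{equation}\label{eq:lux}
D^{-1}\min(\|f\|,\|f\|^q)\leq I_\Phi(f)\leq D\max(\|f\|,\|f\|^q).
\end{equation}

\subsection*{Symmetric spaces}
We refer to \cite{KPS,LT}. Let $f^*$ denote the decreasing rearrangement of $|f|$. A \emph{symmetric space} is a nonzero Banach space $E$ of measurable functions on $(0,\infty)$ such that $h\in E$ and $f^*\leq h^*$ imply $f\in E$ and $\|f\|\leq\|h\|$. If $E$ is separable, step functions with bounded support are dense in it. We put $E(X,\mu)=\{f:f^*\in E\}$. The dilations $D_\lambda f(t)=f(t/\lambda)$ are bounded on $E$. The \emph{upper Boyd index} $q_E\in[1,\infty]$ is the infimum of those $r$ for which $\|D_\lambda\|=O(\lambda^{1/r})$ as $\lambda\to0$.

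\subsection*{Embeddings and averaging}
Consider a map $f$ from a normed space $Z$ to an $L_q$-space such that
\begin{equation}\label{eq:moduli}
\rho_-(\|x-y\|)\leq\|f(x)-f(y)\|_q\leq\rho_+(\|x-y\|),
\end{equation}
with $\rho_\pm:[0,\infty)\to[0,\infty)$ nondecreasing. It is a \emph{coarse embedding} if one can take $\rho_-$ unbounded. It is a \emph{uniform embedding} if one can take $\rho_+(0+)=0$ and $\rho_->0$ on $(0,\infty)$. The next lemma is the averaging argument of Aharoni, Maurey and Mityagin \cite{AMM}, whose version for $L_q$ is due to Naor and Peres \cite{NP}.

\begin{lemma}\label{lem:average}
Let $q\geq1$ and let $f$ satisfy \eqref{eq:moduli}. Let $\Gamma$ be a countable amenable group of affine isometries of $Z$, with the discrete topology. Then there is $\psi\in K^q(\Gamma)$ that vanishes on the stabilizer of $0$ and satisfies $\rho_-(\|g(0)\|)^q\leq\psi(g)\leq\rho_+(\|g(0)\|)^q$.
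\end{lemma}
\begin{proof}
A multiple of $u\mapsto\mathrm{Re}(\zeta u(x))$ embeds $L_q(X)$ isometrically in the real space $L_q(X\times\T)$, so we may assume that the target of $f$ is real. Let $\mathfrak m$ be a right invariant mean on $\Gamma$. Give $\ell_\infty(\Gamma,L_q)$ the seminorm $N(u)=\mathfrak m(h\mapsto\|u(h)\|_q^q)^{1/q}$. Its Hausdorff completion is a Banach lattice in which $N(u)^q=N(u^+)^q+N(u^-)^q$. By Kakutani's theorem \cite[Theorem 1.b.2]{LT}, it is a real $L_q$-space. Right translations act on it by lattice isometries, and $b(g):h\mapsto f(hg(0))-f(h(0))$ is a cocycle. Since $\|hg(0)-h(0)\|=\|g(0)\|$, the function $\psi=N(b)^q$ has the stated properties. It lies in $K^q(\Gamma)$ by Lemma \ref{lem:lattice}.
\end{proof}

\section{Proof of the transfer theorem}\label{sec:transfer}

In \cite{MdlS}, one passes to the Maharam extension, forms a skew product, and takes the formal coboundary of a bump function. We keep the last two steps. The Maharam extension is replaced by a family of measures canonically attached to $\Phi$.

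\begin{lemma}\label{lem:levy}
Let $\Phi$ have upper type $q$ with constant $D$. Let $F(x,\cdot)$ be the least concave majorant of $u\mapsto\Phi(x,u^{1/q})$, and put $\widetilde\Phi(x,t)=F(x,t^q)$. Then $\Phi\leq\widetilde\Phi\leq2D\Phi$. There are a unique number $a(x)\geq0$ and a unique rotation invariant measure $\nu_x$ on $\C^*$ such that
\begin{equation}\label{eq:levy}
\widetilde\Phi(x,t)=a(x)t^q+\int_{\C^*}\min(|\xi|t,1)^q\rd\nu_x(\xi)\qquad(t\geq0),
\end{equation}
and they depend measurably on $x$.
\end{lemma}
\begin{proof}
For $u>0$ and $v\geq0$ we have $\Phi(x,v^{1/q})\leq D(1+v/u)\Phi(x,u^{1/q})$. The right side is affine in $v$, so $F(x,u)\leq2D\Phi(x,u^{1/q})$. Thus $F(x,\cdot)$ is concave, nonnegative and tends to $0$ at $0$. Such a function has a unique representation $au+\int_{(0,\infty)}\min(u,v)\rd m(v)$, in which $a+m((u,\infty))$ is its right derivative at $u$. Formula \eqref{eq:levy} holds exactly when $a(x)=a$ and the image of $\nu_x$ under $\xi\mapsto|\xi|^{-q}$ is $v\rd m(v)$. Finally, $F(x,\cdot)$ is the infimum of the affine majorants with rational coefficients. So $F$ and its right derivative are measurable, and hence so are $a$ and $\nu$.
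\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Let $g$ be a modular isometry as in \eqref{eq:modular}, and let $J=\mathrm d(\mu\circ\theta)/\mathrm d\mu$. Testing the invariance of $I_\Phi$ on multiples of indicator functions gives
\begin{equation}\label{eq:invariance}
J(x)\,\Phi(\theta x,|w(x)|t)=\Phi(x,t)
\end{equation}
for almost every $x$, first for rational $t$ and then for all $t$. Taking the least concave majorant commutes with rescaling the function and the variable, so $\widetilde\Phi$ satisfies \eqref{eq:invariance} as well. The uniqueness in Lemma \ref{lem:levy} yields
\begin{equation}\label{eq:equivariance}
a(x)=J(x)|w(x)|^qa(\theta x),\qquad(\xi\mapsto\xi/w(x))_*\nu_x=J(x)\nu_{\theta x}.
\end{equation}

By the first identity, \eqref{eq:modular} defines an affine isometry of $L_q(X,a\mu)$. The natural map $L_\Phi\to L_q(X,a\mu)$ is continuous and has dense range, so $\alpha$ induces a continuous action on $L_q(X,a\mu)$. Therefore $\psi_1(g)=\int|\alpha_g(0)|^qa\rd\mu$ belongs to $K^q(G)$.

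Next, let $Y=X\times\C^*\times\C$, with the $\sigma$-finite measure $\mathrm d\mu(x)\rd\nu_x(\xi)\rd z$. By the second identity in \eqref{eq:equivariance}, this measure is preserved by
\[T_g(x,\xi,z)=\Big(\theta x,\ \frac{\xi}{w(x)},\ z+\frac{\xi c(x)}{w(x)}\Big).\]
The map $g\mapsto T_g$ is a homomorphism: it is the natural action on the affine functions $u\mapsto\xi u-z$ on the fibers of $X\times\C$. Let $\varphi(z)=\max(1-|z|,0)$, and for $f\in L_\Phi$ put $h_f(x,\xi,z)=\varphi(\xi f(x)-z)$. Then $h_{gf}\circ T_g=h_f$, and
\[\|h_f-h_{f'}\|_q^q=\iint\kappa\big(\xi(f(x)-f'(x))\big)\rd\nu_x(\xi)\rd\mu(x),\]
where $\kappa(u)=\int_\C|\varphi(z+u)-\varphi(z)|^q\rd z$. The function $\kappa$ is radial, continuous, positive away from $0$ and constant for $|u|\geq2$. By dominated convergence, $\kappa(u)/|u|^q$ has a positive finite limit at $0$. Hence $\kappa(u)\asymp\min(|u|,1)^q$, with constants depending only on $q$.

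In particular $\|h_f-h_{f'}\|_q^q$ is at most a constant times $I_\Phi(f-f')$. So $b(g)=h_{\alpha_g(0)}-h_0=h_0\circ T_{\alpha_g}^{-1}-h_0$ is a continuous cocycle with values in the real space $L_q(Y)$, and $\psi_2=\|b\|_q^q$ belongs to $K^q(G)$ by Lemma \ref{lem:lattice}. By \eqref{eq:levy},
\[\psi_1(g)+\psi_2(g)\asymp I_{\widetilde\Phi}(\alpha_g(0))\asymp I_\Phi(\alpha_g(0)),\]
which is the first assertion.

Suppose now that $\Phi(x,t)=t^{p(x)}$. Then $\widetilde\Phi=\Phi$, and \eqref{eq:invariance} gives $p\circ\theta=p$. Where $p(x)=q$, we have $a(x)=1$ and $\nu_x=0$. Elsewhere $a(x)=0$ and, by uniqueness, the image of $\nu_x$ under $\xi\mapsto u\xi$ is $|u|^{p(x)}\nu_x$. At such points $\int\kappa(\xi u)\rd\nu_x(\xi)=\gamma(p(x))|u|^{p(x)}$ with $0<\gamma(p(x))<\infty$. Dividing $\nu_x$ by $\gamma(p(x))$ preserves \eqref{eq:equivariance} and gives $\psi_1(g)+\psi_2(g)=I_\Phi(\alpha_g(0))$.
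\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:boyd}]
Choose $q_E<r<q<p_G$ and a compact symmetric generating neighborhood $Q$ of the identity. There is a constant $C_0$ such that
\begin{equation}\label{eq:uniform}
\sup_G\psi\leq C_0\sup_Q\psi\qquad(\psi\in K^q(G)).
\end{equation}
Otherwise we could find $\psi_n\in K^q(G)$ with $\sup_Q\psi_n\leq2^{-n}$ and $\sup_G\psi_n\geq n$. The series $\sum\psi_n$ would converge uniformly on every $Q^k$, and the $\ell_q$-sum of the corresponding actions would be continuous with unbounded orbits. This contradicts $q<p_G$.

Let $\alpha$ be the given action. Take a continuous compactly supported probability density $\chi$ for the left Haar measure, and set $v=\int\alpha_h(0)\chi(h)\rd h$. Since $\alpha_g(v)=\int\alpha_h(0)\chi(g^{-1}h)\rd h$, we have for $g\in Q$
\[|\alpha_g(v)-v|\leq F:=\|\chi\|_\infty\int_{Q\operatorname{supp}\chi}|\alpha_h(0)|\rd h\in E(X,\mu).\]
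After conjugating by a translation, we may assume that $v=0$.

For $s>0$, the function $\Phi_s(t)=\min(t/s,1)^q$ has upper type $q$ with constant $1$. We have $f^*(t)\leq\|f\|/\phi_E(t)$, and $1/\phi_E(t)\leq\|D_{1/t}\|/\phi_E(1)=O(t^{-1/r})$ as $t\to\infty$. By dominated convergence, $E(X,\mu)$ is continuously included in $L_{\Phi_s}$. It is dense there, so $\alpha$ extends to a continuous action on $L_{\Phi_s}$ by modular isometries. Theorem \ref{thm:transfer} and \eqref{eq:uniform} give a constant $C_1$, independent of $g\in G$ and $s$, such that $I_{\Phi_s}(\alpha_g(0))\leq C_1I_{\Phi_s}(F)$. Since $\min(u,1)^q\leq\sum_{j\geq0}2^{q(1-j)}1_{\{2^ju>1\}}$, we get
\[\mu(|\alpha_g(0)|>s)\leq\sum_{j\geq0}\lambda_j\,\mu(2^jF>s),\qquad\lambda_j=C_12^{q(1-j)}.\]
The right side is the distribution function of a sum of disjointly supported copies of the functions $2^jD_{\lambda_j}F^*$. Hence $\|\alpha_g(0)\|\leq\|F\|\sum_j2^j\|D_{\lambda_j}\|$ for all $g$, and the series converges because $q>r$.
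\end{proof}

\section{Permutation invariant cocycles}\label{sec:additive}

Let $A$ be the group of finitely supported rational sequences, with basis $e_1,e_2,\dots$, and let $S$ be the group of finitely supported permutations of the coordinates. The group $\Gamma=A\rtimes S$ is countable and amenable. Let $A_n$ and $S_n$ be the subgroups supported on the indices larger than $n$.

Fix a norm on the finitely supported real sequences that is invariant under permutations and changes of signs. Put $\phi(k)=\|e_1+\dots+e_k\|$. We assume throughout this section that
\begin{equation}\label{eq:small}
\liminf_{k\to\infty}\phi(k)/\sqrt k=0.
\end{equation}
Since $\phi$ is nondecreasing, we also have $\liminf_m\phi(m^2)/m=0$.

\begin{thm}\label{thm:additive}
Let $1\leq q<\infty$ and $r=\max(q,3)$. Let $\psi\in K^q(\Gamma)$ vanish on $S$, and assume that $\delta=\limsup_{x\in A,\,\|x\|\to0}\psi(x)$ is finite. Then
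\[\Phi(t)=\lim_{k\to\infty}\frac1k\psi\big(t(e_1+\dots+e_k)\big)\]
exists for all $t\in\Q$. It is even and satisfies $\Phi(mt)\leq m^q\Phi(t)$ for all integers $m\geq1$. There is a constant $C_r$ depending only on $r$ such that
\begin{equation}\label{eq:additive}
0\leq\psi(x)^{1/r}-\Big(\sum_i\Phi(x_i)\Big)^{1/r}\leq C_r\delta^{1/r}\qquad(x\in A).
\end{equation}
In particular, $\psi(x)=\sum_i\Phi(x_i)$ when $\delta=0$.
\end{thm}

The first lemma is a variant of the metric cotype inequality for Hilbert spaces \cite{MN08}.

\begin{lemma}\label{lem:hilbert}
Let $k=m^2$ and let $U_1,\dots,U_k$ be commuting unitary operators. For every vector $\xi$,
\[\frac1k\sum_{i=1}^k\|U_i^m\xi-\xi\|^2\leq4\max_{\eps\in\{-1,0,1\}^k}\|U_1^{\eps_1}\cdots U_k^{\eps_k}\xi-\xi\|^2.\]
\end{lemma}
\begin{proof}
Let the $\eps_i$ be independent, equal to $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. For $z\in\T^k$ put $a_i=|z_i-1|^2/4\in[0,1]$, so that $\E z_i^{\eps_i}=1-a_i$. Then
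\[\E\Big|\prod_iz_i^{\eps_i}-1\Big|^2=2-2\prod_i(1-a_i)\geq2-2e^{-\sum a_i}\geq\min\Big(1,\sum_ia_i\Big).\]
On the other hand $|z_i^m-1|^2\leq\min(4,4ka_i)$, so $\frac1k\sum_i|z_i^m-1|^2\leq4\min(1,\sum_ia_i)$. Now integrate against the joint spectral measure of $\xi$.
\end{proof}

We move this to $L_r$ with the Mazur map, in the way spectral gaps are moved in \cite{BFGM}.

\begin{lemma}\label{lem:tail}
Let $2<r<\infty$, let $\pi$ be a representation of $\Gamma$ by linear isometries of an $L_r$-space, and put $P_n=P_{\pi(A_n)}$. If $v$ is fixed by $S_n$, then
\[c_r\|v-P_nv\|\leq\limsup_{y\in A,\,\|y\|\to0}\|\pi(y)v-v\|,\]
where $c_r>0$ depends only on $r$.
\end{lemma}
\begin{proof}
Let $w=v-P_nv$. It is fixed by $S_n$, because $S_n$ normalizes $A_n$. Moreover $P_nw=0$, and $\pi(y)w-w=\pi(y)v-v$ for $y\in A_n$. We may assume that $\|w\|=1$.

The closed convex hull of $\pi(A_n)w$ contains $0$, so some $y\in A_n$ satisfies $\|\pi(y)w-w\|\geq\frac12$. Let $U(g)=M\pi(g)M^{-1}$ be the associated unitary representation and let $\xi=M(w)$. Then $\|U(y)\xi-\xi\|\geq c$, where $c>0$ depends only on $r$.

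Given $m$, choose $k=m^2$ elements $y^1,\dots,y^k$ of the orbit $S_ny$ with disjoint supports. Since $S_n$ fixes $\xi$, we have $\|U(y^i)\xi-\xi\|\geq c$ for each $i$. Lemma \ref{lem:hilbert}, applied to $U_i=U(y^i/m)$, gives an element $z=\frac1m\sum_i\eps_iy^i$ of $A_n$ with $\|U(z)\xi-\xi\|\geq c/2$. Hence $\|\pi(z)w-w\|\geq c_r$ for some $c_r>0$ depending only on $r$. Grouping together the $k$ copies of each coordinate of $y$, we see that $\|z\|\leq\|y\|_{\ell_1}\phi(m^2)/m$. This is arbitrarily small for suitable $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:additive}]
By \eqref{eq:MdlS}, we can write $\psi=\|b\|_r^r$, where $b$ is a cocycle for a representation $\pi$ on an $L_r$-space. Since $b$ vanishes on $S$ and $A$ is abelian, we have for $\sigma\in S$ and $x,y\in A$
\begin{gather}
\pi(\sigma)b(x)=b(\sigma\cdot x),\label{eq:perm}\\
(\pi(y)-1)b(x)=b(x+y)-b(x)-b(y)=(\pi(x)-1)b(y).\label{eq:commute}
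\end{gather}

\emph{Step 1: correcting the cocycle.} If $x$ is supported in $\{1,\dots,n\}$, then $b(x)$ is fixed by $S_n$. By \eqref{eq:commute}, $\|(\pi(y)-1)b(x)\|\leq2\|b(y)\|$. So Lemma \ref{lem:tail} gives
\[\|b(x)-P_nb(x)\|\leq C_r\delta^{1/r},\qquad C_r=2/c_r.\]
The projections $P_n$ converge strongly. Indeed, for $l\geq n$ we have $A_l\subset A_n$, hence $P_nP_l=P_n$. So $\|P_nv\|$ increases to a finite limit and $\|P_nv+P_lv\|\geq2\|P_nv\|$. By uniform convexity, $(P_nv)_n$ is a Cauchy sequence.

The limit $P$ is a contraction. It commutes with $\pi(\Gamma)$, because each element of $\Gamma$ commutes with $A_n$ for large $n$. Thus $b'=Pb$ is a cocycle satisfying \eqref{eq:perm} and \eqref{eq:commute}, and
\begin{equation}\label{eq:close}
0\leq\|b(x)\|-\|b'(x)\|\leq C_r\delta^{1/r}\qquad(x\in A).
\end{equation}

\emph{Step 2: additivity.} Let $x,y\in A$ have disjoint supports. For each $n$ there is $\sigma\in S$ with $\sigma\cdot x=x$ and $\sigma\cdot y\in A_n$. Since $A_n$ fixes $P_nb(x)$,
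\[\|(\pi(y)-1)b'(x)\|=\|(\pi(\sigma\cdot y)-1)b'(x)\|\leq2\|Pb(x)-P_nb(x)\|.\]
Letting $n\to\infty$ gives $b'(x+y)=b'(x)+b'(y)$. Hence $b'(x)=\sum_iu_i(x_i)$ for all $x$, where $u_i(t)=b'(te_i)$.

\emph{Step 3: disjointness.} This step is in the spirit of the Kadec--Pe{\l}czy\'nski dichotomy \cite{KP}. As $\delta<\infty$, the cocycle $b'$ is bounded on a ball around $0$ in $A$. Since $\|b'(x)\|\leq m\|b'(x/m)\|$ for all $m$, there is a constant $L$ with $\|b'(x)\|\leq L(1+\|x\|)$. By Step 2, for any choice of signs,
\[\Big\|\sum_{i\leq k}\pm u_i(t)\Big\|_r\leq2L(1+|t|\phi(k)).\]
The function $\sum_{i\leq k}|u_i(t)|^2$ is the average of $|\sum_{i\leq k}\pm u_i(t)|^2$ over all signs. Fix $s,t\in\Q$ and put $w_i=|u_i(s)|^2+|u_i(t)|^2$. We obtain $\|w_1+\dots+w_k\|_{r/2}=O(\phi(k)^2)$.

By the Banach--Lamperti theorem, applying one surjective linear isometry of $L_r$ to finitely many functions does not change the integral of an expression that is homogeneous of degree $r$ in their moduli. So, by \eqref{eq:perm}, the number $\gamma=\int w_i^{r/2-1}w_j$ is the same for all pairs $i\neq j$. H\"older's inequality gives
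\[(k-1)\gamma\leq\|w_1\|_{r/2}^{r/2-1}\,\|w_1+\dots+w_k\|_{r/2}=O(\phi(k)^2).\]
By \eqref{eq:small}, $\gamma=0$. Therefore $u_i(s)$ and $u_j(t)$ have disjoint supports whenever $i\neq j$.

It follows that $\|b'(x)\|^r=\sum_i\Phi(x_i)$, where $\Phi(t)=\|u_1(t)\|^r$. Now \eqref{eq:close} is \eqref{eq:additive}, and taking $x=t(e_1+\dots+e_k)$ gives the limit formula for $\Phi$. The other properties of $\Phi$ follow from this formula, since $\psi(-x)=\psi(x)$ and $\psi(mx)\leq m^q\psi(x)$ for $\psi\in K^q(\Gamma)$.
\end{proof}

\section{Proof of the converse theorems}\label{sec:converse}

\begin{proof}[Proof of Theorem \ref{thm:exponent} and Corollary \ref{cor:snow}]
The implication (iii)$\Rightarrow$(i) is \eqref{eq:MdlS}. For (i)$\Rightarrow$(ii), let $\ell_p$ act on itself by translations and take $f(x)=\beta_x(0)$.

Assume (ii), and suppose first that $q\geq1$. The $\ell_p$-norm satisfies \eqref{eq:small} because $p>2$. Lemma \ref{lem:average} gives $\psi\in K^q(A\rtimes S)$ that vanishes on $S$ and satisfies $\psi(x)\asymp\omega(\|x\|_p)^q$ on $A$. Theorem \ref{thm:additive} applies with $\delta=0$, so $\psi(t(e_1+\dots+e_k))=k\psi(te_1)$. Hence
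\[\omega(k^{1/p}t)^q\asymp k\,\omega(t)^q,\]
uniformly over integers $k\geq1$ and rationals $t>0$. As $\omega$ is monotone, we get $\omega(s)^q/s^p\asymp\omega(t)^q/t^p$ for all real $s\geq t$. Given $s>0$, choose a rational $0<t\leq\min(s,1)$ and compare both $s$ and $1$ with $t$. This yields $\omega(s)^q\asymp\omega(1)^qs^p$, and $\omega(1)>0$ since $\omega$ is not identically zero. Finally $m^p\asymp\psi(me_1)\leq m^q\psi(e_1)$ for all $m$, so $p\leq q$.

If $q<1$, then (ii) cannot hold. Indeed, \eqref{eq:MdlS} applied to translations embeds $(L_q,\|\cdot\|_q^q)$ isometrically in an $L_1$-space, and the case already treated, with $\omega^q$ in place of $\omega$, would give $p\leq1$.

In Corollary \ref{cor:snow}, necessity is the case $\omega(t)=t^\theta$, as $L_p$ contains $\ell_p$. Sufficiency is \cite[Remark 5.10]{MN04}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spaces}]
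Assume (iv). An affine isometry with measure preserving linear part is a modular isometry of $L_\Phi$. So Theorem \ref{thm:transfer} and \eqref{eq:lux} give (i). Applied to the translation action of $E$, they also give (iii). The translation action likewise shows that (i) implies (ii).

It remains to deduce (iv) from the existence of a coarse or uniform embedding, with moduli $\rho_\pm$.

\emph{Step 1: finding a modular.} Let $A^{(n)}$ be the rational span of the indicators of the intervals $(j2^{-n},(j+1)2^{-n}]$, $j\geq0$. Let $S^{(n)}$ be the group that permutes finitely many of these intervals by translations. The groups $A^{(n)}\rtimes S^{(n)}$ increase with $n$, and their union is a countable amenable group of affine isometries of $E$. Let $\psi$ be the function given by Lemma \ref{lem:average} for this union.

Theorem \ref{thm:additive} applies to each $A^{(n)}\rtimes S^{(n)}$, with $\delta\leq\rho_+(0+)^q$. It produces the function
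\[\Phi_n(t)=\lim_k\frac1k\psi\big(t1_{(0,k2^{-n}]}\big)=2^{-n}\Phi_0(t).\]
Put $I(x)=\int_0^\infty\Phi_0(x(u))\rd u$ for $x\in\mathcal A=\bigcup_nA^{(n)}$. By \eqref{eq:additive},
\[I(x)\leq\rho_+(\|x\|)^q,\qquad\rho_-(\|x\|)^{q/r}\leq I(x)^{1/r}+C_r\rho_+(0+)^{q/r}.\]
Set $\lambda=\rho_+(1)^q+1$ in the coarse case and $\lambda=\rho_-(1)^q/2$ in the uniform case. In both cases there are $\eps,R>0$ such that $\|x\|\leq\eps$ implies $I(x)\leq\lambda$, and $I(x)\leq\lambda$ implies $\|x\|\leq R$.

\emph{Step 2: making it monotone.} For real $t\geq0$, let $\Psi(t)=\lambda^{-1}\sup\{\Phi_0(s):s\in\Q,\ |s|\leq t\}$. Decreasing the moduli of the values of a step function does not increase its norm. Therefore
\begin{equation}\label{eq:sandwich}
\|x\|\leq\eps\implies\int\Psi(|x|)\leq1\implies\|x\|\leq R\qquad(x\in\mathcal A).
\end{equation}
We still have $\Psi(mt)\leq m^q\Psi(t)$ for integers $m\geq1$. By \eqref{eq:sandwich}, $\Psi$ is finite near $0$ and not identically zero. Hence $0<\Psi<\infty$ on $(0,\infty)$, and $\Psi(ut)\leq(2u)^q\Psi(t)$ for real $u\geq1$.

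\emph{Step 3: making it convex.} Fix an integer $N\geq R/\eps$. Given a rational $t>0$, choose a dyadic number $\ell$ with $\frac12\leq\ell\Psi(t)\leq1$. By \eqref{eq:sandwich}, $t\phi_E(\ell)\leq R$. The triangle inequality then gives $\frac{t}{Nm}\phi_E(m\ell)\leq\eps$ for every integer $m\geq1$. By \eqref{eq:sandwich} again,
\[m\ell\,\Psi\Big(\frac t{Nm}\Big)\leq1\leq2\ell\,\Psi(t),\qquad\text{so}\qquad\Psi(t/m)\leq\frac{2N^q}m\Psi(t).\]
Since $\Psi$ is nondecreasing and $\Psi(2t)\leq2^q\Psi(t)$, there is a constant $C$ such that $\Psi(s)/s\leq C\Psi(t)/t$ for all real $0<s\leq t$. The function
\[\Phi(t)=\int_0^t\sup_{0<s\leq u}\frac{\Psi(s)}s\rd u\]
is convex, and $2^{-q}\Psi(t)\leq\Psi(t/2)\leq\Phi(t)\leq C\Psi(t)$. So $\Phi$ has upper type $q$, and by \eqref{eq:sandwich} the norms of $E$ and $L_\Phi$ are equivalent on $\mathcal A$, hence on $\mathcal A+i\mathcal A$. This set is dense in both spaces, and in both spaces norm convergence implies convergence in measure. Thus $E=L_\Phi$.
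\end{proof}

\section{The isometry group of $L_p$}\label{sec:isom}

In this section $L_p=L_p(X)$ with $X=[0,1]$. We denote by $K$ the group of its surjective linear isometries and by $\tau_f$ the translation by $f$. The spaces $L_p(B)$, for $B\subset X$ of positive measure, are all isometric. The next lemma is a known type of statement (property (OB) in the sense of Rosendal \cite{Rosendal}), and we give a direct proof.

\begin{lemma}\label{lem:OB}
If $2<p<\infty$, every continuous isometric action of $K$ on a metric space has bounded orbits.
\end{lemma}
\begin{proof}
Let $K_B$ be the subgroup that fixes $L_p(X\setminus B)$ pointwise. For $u\in K_B$ we have $\|uf-f\|\leq2\|f1_B\|$. So any given neighborhood of the identity contains $K_B$ when $B$ is small enough, and such a $K_B$ has bounded orbits. The groups $K_B$ with $0<|B|<1$ are conjugate, so they all have bounded orbits.

Split $X$ into three intervals $X_1,X_2,X_3$ and put $H_i=K_{X\setminus X_i}$. It suffices to write each $u\in K$ as a product of four elements of $H_1\cup H_2\cup H_3$. If $B$ and $B'$ are subsets of $X\setminus X_i$, neither null nor conull in it, then every isometry of $L_p(B)$ onto $L_p(B')$ extends to an element of $H_i$.

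Write $uL_p(X_1)=L_p(B)$. Choose $j$ with $|X_j\setminus B|>0$, and let $\{i,j,k\}=\{1,2,3\}$. Some $h_1\in H_i$ moves $B\setminus X_i$ into one half of $X_j$. Then $h_1uL_p(X_1)=L_p(B')$, where $B'$ is neither null nor conull in $X_i\cup X_j$. Some $h_2\in H_k$ maps $L_p(B')$ onto $L_p(X_j)$. Finally, for $l\notin\{1,j\}$, some $h_3\in H_l$ extends the inverse of $h_2h_1u:L_p(X_1)\to L_p(X_j)$. Then $h_3h_2h_1u\in H_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isom}]
By Lemma \ref{lem:OB} and the uniform convexity of $L_q$, the group $K$ fixes a point $v$. The function $\psi(g)=\|\beta_g(v)-v\|_q^q$ is then bi-invariant under $K$. If a unit vector $f$ has support $B$, there is an isometry of $L_p(B)$ onto $L_p$ that sends $f$ to $1$. So $K$ is transitive on the unit vectors whose support is not conull. These are dense in the sphere, hence $\psi(g)=\omega(\|g(0)\|_p)$ for a continuous function $\omega$.

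Identify $L_p$ with $\ell_p(L_p)$, and let $e_i$ be the constant function $1$ in the $i$th summand. This realizes the group $A\rtimes S$ of Section \ref{sec:additive} inside $\Isom(L_p)$, with $S\subset K$ and with the $\ell_p$-norm on $A$. Theorem \ref{thm:additive} with $\delta=0$ gives $\omega(k^{1/p}t)=k\omega(t)$ for rational $t>0$, and then for all $t>0$ by continuity. So $\omega(t)=\omega(1)t^p$ whenever $t^p$ is rational, and hence always. Put $C=\omega(1)$. Since $\omega(2)\leq2^q\omega(1)$, we have $C=0$ if $q<p$.

Suppose that $q=p$, that the linear part $\pi$ of $\beta$ is measure preserving, and that $C>0$. The map $b(f)=\beta_{\tau_f}(v)-v$ fixes $0$ and multiplies distances by $C^{1/p}$. Its target is strictly convex, so it is real linear. Therefore
\[\|b(e_1)+b(e_2)\|^p+\|b(e_1)-b(e_2)\|^p=2\|b(e_1)\|^p+2\|b(e_2)\|^p.\]
By the equality case of Clarkson's inequality \cite{Lamperti}, $b(e_1)$ and $b(e_2)$ have disjoint supports. The vectors $e_1$, $e_2$ and $2^{-1/p}(e_1+e_2)$ lie in one $K$-orbit, and $b(uf)=\pi(u)b(f)$ for $u\in K$. So the moduli of their images under $b$ have the same distribution function $d$, which gives $d(s)=2d(2^{1/p}s)$. Thus $s^pd(s)$ is invariant under $s\mapsto2^{1/p}s$. It tends to $0$ at infinity, because $b(e_1)$ is $p$-integrable. Hence $d=0$, which contradicts $C>0$.
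\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:isom}]
The case $p\leq q$ is \cite[Corollary 4]{MdlS}, and the argument given there also handles $q<p\leq2$, as follows. By \eqref{eq:MdlS} and \eqref{eq:gauss}, there is a continuous homomorphism $\Theta:\Isom(L_p)\to\Isom(L_q)$ with $\|\Theta(g)(0)\|_q=\|g(0)\|_p^{p/2}$. (We remove atoms by taking a product with $[0,1]$.) If $\Theta(g_n)\to\mathrm{id}$, then $\Theta(\tau_f^{-1}g_n\tau_f)(0)\to0$, so $g_n(f)\to f$ for every $f$. Thus $\Theta$ is a homeomorphism onto its image. The image is a Polish subgroup, hence closed.

Conversely, suppose that $p>\max(2,q)$ and that there is an embedding. By the case $p\leq q$, we may increase $q$ and assume that $2<q<p$. By Theorem \ref{thm:isom}, the image fixes a point, which we may take to be $0$. Conjugating by the Mazur map and restricting to translations, we get a topological group embedding $f\mapsto U_f$ of $L_p$ into the unitary group of $L_2$. If $(\xi_n)$ is dense in the unit sphere of $L_2$, then $f\mapsto(2^{-n}U_f\xi_n)_n$ is a uniform embedding of $L_p$ into a Hilbert space. For $p>2$ no such embedding exists \cite{AMM}.
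\end{proof}

\begin{question}
By Theorem \ref{thm:isom}, every number in $(2,\infty)$ is the critical constant of a Polish group. Is it also the critical constant of a finitely generated group?
\end{question}

\end{document}
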